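\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\MT}{MT}

\title{Mixed motives and regulators over Artinian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an Artinian local $k$-algebra with residue field $k\subseteq\mathbb{C}$. We construct a Tannakian category of mixed motives over $A$, which contains objects $h^q(X)$ for every smooth projective $X/A$. When $A$ is a complete intersection, we prove the infinitesimal part of Beilinson's conjectural description of $K$-theory by extensions of motives, for every $X$ and in all weights and degrees. When $k$ is a number field, we prove that a mixed Tate category whose extension groups are the $K$-groups of $A$ exists if and only if $A$ is a complete intersection. For the dual numbers, such a category was predicted by Bloch, Esnault and Goncharov. For $k[t]/(t^m)$ we determine its structure and its regulators. In weight two these are \"Unver's additive dilogarithms.
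\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to construct a category of mixed motives over rings with nilpotents and to prove that its extension groups compute infinitesimal $K$-theory. We begin with the picture over a field.

Let $X$ be a smooth projective variety over a field $k$. Beilinson \cite{Be} conjectured that there is an abelian category of mixed motives, containing objects $h^q(X)$, together with a degenerate spectral sequence
\begin{equation}\label{beil}
E_2^{p,q}=\Ext^p(\Q,h^q(X)(n))\Longrightarrow K_{2n-p-q}(X)^{(n)}.
\end{equation}
Regulators should be periods of these extensions. For $k\subseteq\mathbb{C}$, Nori's category \cite{HM} is a candidate, but (\ref{beil}) is open. When $k$ is a number field and $X$ is a point, it holds in the category $\MT(k)$ of mixed Tate motives \cite{Le}, \cite{DG}.

Over $k_m:=k[t]/(t^m)$ the regulators were found before the category. Bloch and Esnault \cite{BE} constructed an additive dilogarithm and proposed a theory of mixed Tate motives over $k_2$. Goncharov \cite[\S4.1]{Gon} predicted, for $A=k_2$, a mixed Tate category in which
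\begin{equation}\label{gonch}
\Ext^i(\Q,\Q(n))\simeq K_{2n-i}(A)^{(n)}.
\end{equation}
\"Unver constructed additive dilogarithms $\ell i_{m,r}$ for all $m<r<2m$ \cite{U1}, additive polylogarithms for $m=2$ \cite{U2}, regulators on curves and cycles over $k_m$ \cite{U3}, and volumes of tetrahedra \cite{U4}. In \cite{U3} he expects his invariants to be regulators on a category of motives which remained to be constructed.

Let us describe our construction. Write $A=P/I$ with $P=k[[x_1,\dots,x_e]]$. A motive over $k$ has a de Rham realization $H$, with a Hodge filtration and a Gauss--Manin connection relative to $\Q$. We define a motive over $A$ to be a motive over $k$ together with a lifting of the Hodge filtration to $H\otimes_kP$ which has the form
$$F^p=\bigoplus_i I^{p-p_i}e_i$$
and satisfies Griffiths transversality. These objects form a Tannakian category $\M(A)$. Every smooth projective $X/A$ has motives $h^q(X)$ in it, whether or not $X$ lifts to $P$.

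Let $X_0$ be the closed fiber of $X$, and let $\Ext^p(\Q,M)^\circ$ denote the relative extension groups for the reduction functor $\M(A)\to\M(k)$. Our main theorem, Theorem \ref{main}, says that if $A$ is a complete intersection, then there is a spectral sequence, degenerating at $E_2$,
\begin{equation}\label{infbeil}
E_2^{p,q}=\Ext^p(\Q,h^q(X)(n))^\circ\Longrightarrow K_{2n-p-q}(X,X_0)^{(n)}.
\end{equation}
Thus the infinitesimal part of Beilinson's conjecture holds unconditionally.

Over a number field we obtain the whole of (\ref{gonch}), and the exact range of its validity. By Theorem \ref{tate}, a mixed Tate category satisfying (\ref{gonch}) exists \emph{if and only if} $A$ is a complete intersection. For $A=k_m$, an object of our category is a mixed Tate motive over $k$ with arbitrary operators $a_{n,r}$ of degree $-n$ on its de Rham realization, for $(n-1)m<r<nm$. These operators are the regulators. They give additive polylogarithms of every weight and modulus, and in weight two they give $\ell i_{m,r}$. We deduce the infinitesimal form of Zagier's conjecture.

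We now compare this with earlier work. Krishna and Park \cite{KP} constructed a triangulated category of motives over $k_m$ from additive higher Chow groups. Elmanto and Morrow \cite{EM} constructed motivic cohomology for all $\Q$-schemes. The description of relative $K$-theory by differential forms goes back to Goodwillie \cite{Goo}, and its use for deformations of cycles to \cite{GG} and \cite{BEK}. What we add is the abelian category and the computation of all its relative extension groups. Describing deformations by liftings of the Hodge filtration is the idea of Grothendieck--Messing theory, and our filtered modules are filtered crystals in characteristic zero. The use of the absolute connection to obtain higher extensions follows Asakura \cite{As} and M.~Saito \cite{Sa}. The key Lemma \ref{poincare} uses the logarithm motive \cite{BD} and is modelled on the Poincar\'e lemmas of $p$-adic Hodge theory.

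We prove nothing new about (\ref{beil}) for the closed fiber. We also do not treat the cycle complexes of \cite{U3}.

The paper is organized as follows. In \S2, we recall what we need from $K$-theory. In \S3, we construct $\M(A)$, and in \S4, we compute its relative extension groups. In \S5, we construct $h^q(X)$. In \S6, we prove the main theorem and specialize to mixed Tate motives and their regulators.

{\bf Convention.} All $K$-groups are non-connective and tensored with $\Q$, and $(n)$ denotes the Adams eigenspace of weight $n$. The field $k$ has characteristic $0$. Differentials are relative to $\Q$ unless a base is indicated. For an ideal $I$ we put $I^a=(1)$ when $a\le0$.

\section{Infinitesimal $K$-theory and the de Rham complex}

The results in this section are known. For $X$ of finite type over $k$, let $L\Omega_X^{<n}$ be the derived de Rham complex modulo the $n$-th step of the Hodge filtration. If $X=\operatorname{Spec}B$ and $Q\to B$ is a resolution by a free graded-commutative dg $k$-algebra, it is the total complex $\Omega_Q^{<n}$ of forms of degree less than $n$.

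\begin{theorem}[\cite{Goo}, \cite{CHW}; see also {\cite[\S1]{EM}}]\label{goodwillie}
If $X_0\subseteq X$ is defined by a nilpotent ideal, then $K_{2n-i}(X,X_0)^{(n)}$ is naturally isomorphic to $H^{i-1}$ of the mapping fiber of
$$R\Gamma(X,L\Omega_X^{<n})\to R\Gamma(X_0,L\Omega_{X_0}^{<n}).$$
\end{theorem}

Suppose that $X$ is closed in a smooth $k$-scheme $Y$, with ideal $J$. Let $F^n_J\Omega_Y^\bullet$ be the subcomplex with terms $J^{n-j}\Omega^j_Y$. If the immersion is regular, then $L\Omega_X^{<n}\simeq\Omega_Y^\bullet/F_J^n\Omega_Y^\bullet$, naturally in the pair $(X,Y)$ \cite[VIII.2]{Il}, \cite{FT}. This gives the following.

\begin{corollary}\label{kformula}
If $X$ and $X_0$ are both regularly immersed in $Y$, with ideals $J$ and $J_0$, then
$$K_{2n-i}(X,X_0)^{(n)}\simeq H^{i-1}(X_0,F^n_{J_0}\Omega_Y^\bullet/F^n_J\Omega_Y^\bullet).$$
\end{corollary}

\section{Construction of the category $\M(A)$}

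\subsection{Description of the construction}

A \emph{filtered connection} over $k$ is a finite dimensional $k$-space $H$ with an integrable connection $\nabla:H\to H\otimes_k\Omega^1_k$ and a finite decreasing filtration such that $\nabla F^pH\subseteq F^{p-1}H\otimes\Omega^1_k$.

We fix a neutral Tannakian category $\M(k)$ over $\Q$, with unit object $\Q$, and a tensor functor $M\mapsto M_{dR}$ to filtered connections. We assume:
\begin{itemize}
\item[(M1)] The functors $M\mapsto F^pM_{dR}$ are exact.
\item[(M2)] There is an invertible object $\Q(-1)$ whose realization is spanned by a horizontal vector of filtration degree $1$. For every $u\in k^\times$ there is an extension $0\to\Q\to K_u\to\Q(-1)\to0$ whose realization has a basis $1,\ell$ with $\ell\in F^1$ and $\nabla\ell=d\log u$.
\end{itemize}
When we speak of $h^q(X)$, we also assume:
\begin{itemize}
\item[(M3)] For every smooth projective $X_0/k$ there are functorial objects $h^q(X_0)$ with realization $H^q_{dR}(X_0/k)$.
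\end{itemize}

For $k\subseteq\mathbb{C}$, Nori's category satisfies all three conditions. Indeed, the Hodge filtration and the Gauss--Manin connection on the cohomology of pairs extend to it by its universal property. Condition (M1) is the strictness of morphisms of mixed Hodge structures, and $K_u=H^1(\mathbb{G}_m,\{1,u\})$ for $u\ne1$. For a number field, $\MT(k)$ satisfies (M1) and (M2) \cite[\S2]{DG}.

Let $P=k[[x_1,\dots,x_e]]$, with maximal ideal $\m$. Let $I$ be $\m$-primary and $A=P/I$. Put
$$W:=\Omega^1_k\oplus k\,dx_1\oplus\dots\oplus k\,dx_e,\qquad \Omega^j_P:=(\Lambda^j_kW)[[x_1,\dots,x_e]].$$
Thus $\Omega_P^\bullet$ is the $\m$-adically completed de Rham complex, and $N\otimes_P\Omega_P^j=N\otimes_k\Lambda^jW$ if $N$ has finite length. For a filtered connection $H$, we give $H_P:=H\otimes_kP$ the product connection. We denote the reduction $H_P\to H$ by $v\mapsto\bar v$.

\begin{definition}
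An \emph{$A$-filtration} on $H$ is a decreasing filtration of $H_P$ such that:
\begin{itemize}
\item[(F1)] there are a basis $(e_i)$ of $H_P$ and integers $p_i$ with
$$F^pH_P=\bigoplus_iI^{p-p_i}e_i,\qquad F^pH=\bigoplus_{p_i\ge p}k\bar e_i;$$
\item[(F2)] $\nabla F^pH_P\subseteq F^{p-1}H_P\cdot\Omega^1_P$.
\end{itemize}
We call $(e_i)$ and $(\bar e_i)$ \emph{adapted} bases, and $p_i$ the degree of $e_i$. An object $M$ of $\M(A)$ is an object $M_0$ of $\M(k)$ with an $A$-filtration on its realization. A morphism is a morphism in $\M(k)$ whose realization, extended $P$-linearly, preserves the $A$-filtrations.
\end{definition}

If $\nabla e_i=\sum_je_j\omega_{ji}$, then (F2) is equivalent to
\begin{equation}\label{matrix}
\omega_{ji}\in I^{p_i-p_j-1}\Omega^1_P,
\end{equation}
because $dI^a\subseteq I^{a-1}\Omega^1_P$. In particular, an adapted basis of $H$ defines an $A$-filtration. We call the resulting objects \emph{constant}. They give a section of the reduction functor $M\mapsto M_0$.

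\subsection{Proof that $\M(A)$ is Tannakian}

\begin{lemma}\label{basis}
Assume (F1). If the reductions of elements $e_i'\in F^{p_i'}H_P$ form an adapted basis of $H$ with degrees $p'_i$, then $(e'_i)$ is an adapted basis of $H_P$.
\end{lemma}

\begin{proof}
It is a basis by Nakayama's lemma, and the $p_i'$ are a permutation of the $p_i$. Hence the submodules $\bigoplus_iI^{p-p'_i}e'_i\subseteq F^pH_P$ have the same finite colength in $H_P$.
\end{proof}

\begin{proposition}\label{tannakian}
The category $\M(A)$ is neutral Tannakian. The functors $M\mapsto M_0$ and $M\mapsto F^pH_P$ are exact.
\end{proposition}

\begin{proof}
Let $f:M\to M'$ be a morphism. By (M1), the map $f:H\to H'$ is strict. So there are adapted bases $(\bar a_i,\bar b_j)$ of $H$ and $(f\bar b_j,\bar c_l)$ of $H'$, where $f\bar a_i=0$ and $f\bar b_j$ has the same degree as $\bar b_j$. Lift $\bar a_i,\bar b_j,\bar c_l$ to the corresponding steps of the $A$-filtrations. By Lemma \ref{basis}, $(a_i,b_j)$ and $(fb_j,c_l)$ are adapted bases.

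The $fb_j$ form a basis of $f(H)_P$, so $fa_i=\sum_j\lambda_{ij}fb_j$ with $\lambda_{ij}\in\m\cap I^{\deg a_i-\deg b_j}$. Replacing $a_i$ by $a_i-\sum_j\lambda_{ij}b_j$, we may assume that $fa_i=0$. Thus, as a map of filtered modules, $f$ is a split projection followed by a split inclusion. The induced filtrations on its kernel and cokernel therefore satisfy (F1) and (F2), and its image and coimage agree. This proves that $\M(A)$ is abelian and that the functors are exact.

Tensor products and duals are defined by the adapted bases $e_i\otimes e_j'$ and $e_i^\vee$, of degrees $p_i+p'_j$ and $-p_i$. Both operations preserve (\ref{matrix}), and evaluation and coevaluation are filtered. Composing the faithful reduction functor with a fiber functor of $\M(k)$ gives a fiber functor.
\end{proof}

\subsection{Behaviour with respect to change of ring}

Let $A'=P'/I'$, and let $\varphi:P\to P'$ be a local $k$-algebra map with $\varphi(I)\subseteq I'$. Let $\varphi^*F^p$ be the $P'$-span of $\sum_{a\ge0}I'^a\varphi(F^{p-a}H_P)$. This is an $A'$-filtration with adapted basis $\varphi(e_i)$.

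\begin{lemma}\label{taylor}
The filtration $\varphi^*F$ depends only on the induced map $A\to A'$. Hence $\M(A)$ is independent of the presentation of $A$, and is functorial in $A$.
\end{lemma}

\begin{proof}
Let $\psi$ be congruent to $\varphi$ modulo $I'$, and let $v\in F^pH_P$. Taylor's formula gives
$$\psi(v)=\sum_\nu\frac{(\psi(x)-\varphi(x))^\nu}{\nu!}\,\varphi(\partial_x^\nu v).$$
By (F2), $\partial_x^\nu v\in F^{p-|\nu|}H_P$. So every term lies in the closed submodule $\varphi^*F^p$. The reverse inclusion follows by symmetry.
\end{proof}

Apply this to the identity and to $x\mapsto0$, viewed as maps $(P,I)\to(P,\m)$. We see that every $A$-filtration is contained in
$$F^p_\m H_P:=\sum_{a\ge0}F^{p-a}H\otimes\m^a,$$
and that an adapted basis for $F$ is also adapted for $F_\m$. When $I=\m$, the only $A$-filtration is $F_\m$.

\section{The infinitesimal part of the extension groups}

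\subsection{Preliminaries}

Let $G_A$ and $G_k$ be the Tannaka groups of $\M(A)$ and $\M(k)$. Extension groups can be computed by injective resolutions in the categories of ind-objects, that is, of all representations. Reduction and its section give $G_A=U\rtimes G_k$ for some affine group scheme $U$. The restriction of the regular representation of $G_A$ to $G_k$ is therefore injective. Hence reduction preserves injective ind-objects.

For an injective resolution $M\to J^\bullet$, let $\Ext^i(\Q,M)^\circ$ be the $i$-th cohomology of the mapping fiber of $\Hom(\Q,J^\bullet)\to\Hom(\Q,J_0^\bullet)$. There is an exact sequence
$$\cdots\to\Ext^i(\Q,M)^\circ\to\Ext^i_{\M(A)}(\Q,M)\to\Ext^i_{\M(k)}(\Q,M_0)\to\cdots.$$
For constant $M$ it breaks up into split short exact sequences.

Let $H$ be the realization of $M_0$. By (F2), the connection defines complexes, in degrees $j\ge0$,
$$D^j(M):=(H_P/F^{-j}H_P)\otimes_k\Lambda^jW,\qquad D^j_\m(M):=(H_P/F_\m^{-j}H_P)\otimes_k\Lambda^jW.$$
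Let $C(M)$ be the kernel of the surjection $D(M)\to D_\m(M)$. Thus
\begin{equation}\label{C}
C^j(M(n))=(F^{n-j}_\m H_P/F^{n-j}H_P)\otimes_k\Lambda^jW.
\end{equation}
The functor $C$ is exact by Proposition \ref{tannakian}. We extend it to ind-objects by passing to the colimit.

\subsection{The logarithm}

Choose a transcendence basis of $k$ over $\Q$. The logarithmic differentials of its elements, together with the $dx_i$, form a basis $(w_\alpha)$ of $W$. For each $\alpha$ there is an extension $K_\alpha$ of $\Q(-1)$ by $\Q$ in $\M(A)$ with an adapted basis $1,\ell_\alpha$, of degrees $0,1$, such that $\nabla\ell_\alpha=w_\alpha$. For $w_\alpha=d\log u$ we take the constant object $K_u$. For $w_\alpha=dx_i$ we take $\Q\oplus\Q(-1)$, with horizontal basis $1,\epsilon$, and put $\ell_\alpha=\epsilon+x_i$.

Let $\Lg$ be the colimit of the objects $\bigotimes_{\alpha\in S}\Sym^NK_\alpha$, over $N$ and finite sets $S$, with transition maps given by $\Q\to K_\alpha$. Its realization is the polynomial ring $P[\ell_\alpha]$, and the monomials form an adapted basis. There is a monomorphism $\Q\to\Lg$.

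\begin{lemma}\label{poincare}
For every $M$ and every $i>0$ we have $H^iC(M\otimes\Lg)=0$.
\end{lemma}

\begin{proof}
Setting all $\ell_\alpha$ equal to $0$ defines a map from $D(M\otimes\Lg)$ to $H_P/F^0H_P$, placed in degree $0$. We show that it is a quasi-isomorphism.

Filter the source by the subcomplexes with terms $(F^{p-j}/F^{-j})\otimes\Lambda^jW$, for $p\le0$. This filtration is finite, since the degrees of the monomials are non-negative. Let $S^b\subseteq k[\ell_\alpha]$ be the space of homogeneous polynomials of degree $b$. For $p<0$, the $p$-th graded piece has in degree $j$ the term
$$\bigoplus_{a+b+j=p}\gr_F^aH_P\otimes_kS^b\otimes_k\Lambda^jW.$$
Its differential has two parts. One comes from the connection on $H_P$ and lowers $a$ by one. The other preserves $a$ and is the Koszul differential $\sum_\alpha w_\alpha\,\partial/\partial\ell_\alpha$.

Now filter by $a$, which takes finitely many values. Since $(w_\alpha)$ is a basis of $W$, the complex $\bigoplus_{b+j=p-a}S^b\otimes\Lambda^jW$ is a homogeneous part of the de Rham complex of $k[\ell_\alpha]$ over $k$. It is acyclic unless $a=p$. Hence the $p$-th graded piece maps quasi-isomorphically to $\gr^p_FH_P$, as required.

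The same argument applies to $D_\m$. Therefore $C(M\otimes\Lg)$ is quasi-isomorphic to the kernel of the surjection $H_P/F^0H_P\to H_P/F^0_\m H_P$, placed in degree $0$.
\end{proof}

\subsection{Computation of the extension groups}

\begin{theorem}\label{ext}
For every $A$ and every $M\in\M(A)$ there are natural isomorphisms
$$\Ext^i(\Q,M)^\circ\simeq H^{i-1}C(M).$$
\end{theorem}

\begin{proof}
A morphism $f:\Q\to M_0$ gives a horizontal vector $f(1)\otimes1\in F^0_\m H_P$, and so a class $o(f)\in H^0C(M)$. This class vanishes exactly when $f$ is a morphism in $\M(A)$. Thus
\begin{equation}\label{left}
0\to\Hom(\Q,M)\to\Hom(\Q,M_0)\xrightarrow{\ o\ }H^0C(M)
\end{equation}
is exact.

Suppose that a class in $H^0C(M)$ is represented by $v\in F^0_\m H_P$, so that $\nabla v\in F^{-1}H_P\cdot\Omega^1_P$. Put $E_0=M_0\oplus\Q$, and let $\epsilon$ be the generator of the realization of the second summand. Add $\epsilon-v$, in degree $0$, to an adapted basis of $H_P$. Then (F1) holds because $\bar v\in F^0H$, and (F2) holds by the condition on $\nabla v$. We obtain a monomorphism $M\to E$. In $H^0C(E)$ the class of $v$ equals that of $\epsilon$, which lies in the image of $o$.

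Now let $J$ be an injective ind-object. A class in $H^iC(J)$ comes from some subobject $M\in\M(A)$ of $J$. The inclusion $M\to J$ extends along the monomorphisms $M\to E$ and $M\to M\otimes\Lg$. The first shows that $o$ is surjective for $J$. The second, with Lemma \ref{poincare}, shows that $H^iC(J)=0$ for $i>0$.

For an injective resolution $M\to J^\bullet$, we conclude from (\ref{left}) and the exactness of $C$ that there are quasi-isomorphisms
$$\Hom(\Q,J_0^\bullet)/\Hom(\Q,J^\bullet)=H^0C(J^\bullet)\longrightarrow\operatorname{Tot}C(J^\bullet)\longleftarrow C(M).$$
The complex on the left is the mapping fiber shifted by one.
\end{proof}

\begin{remark}
We do not claim that every $A$-filtration comes from geometry. But the proof uses only constant objects, tensor products and extensions. So Theorem \ref{ext} holds for every full Tannakian subcategory which contains the constant objects and is closed under subquotients and extensions. In Theorem \ref{main} one may therefore replace $\M(A)$ by the smallest such subcategory containing the $h^q(X)$.
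\end{remark}

\section{Construction of the motive of a smooth projective scheme}

\subsection{Description of the construction}

Let $X/A$ be smooth and projective, with closed fiber $X_0$, and put $H^q:=H^q_{dR}(X_0/k)$. Choose a closed immersion $X\subseteq Z_A$, where $Z$ is a product of projective spaces over $\Q$. Put $Y:=Z\times_\Q\mathbb{A}^e_k$, and let $J\subseteq J_0$ be the ideals of $X$ and $X_0$ in $Y$. They define the same adic topology.

Let $R$ be the total \v{C}ech complex, for a finite affine cover of $X_0$, of the completion of $\Omega^\bullet_{Y/\mathbb{A}^e_k}$ along $X_0$. It is a bounded complex of $P$-modules. The subsheaves $J^{p-j}\Omega^j$ define a complete filtration $F^pR$, with $I^aF^pR\subseteq F^{p+a}R$.

Let $R_0$ be the analogous filtered complex for $X_0\subseteq Z_k$. By the formal Poincar\'e lemma it is filtered quasi-isomorphic to the de Rham complex of $X_0/k$ with its Hodge filtration; see \cite{Ha}. Forgetting the filtrations, we have $R=R_0[[x_1,\dots,x_e]]$. Therefore $H^q(R)=H^q_P$, and we define
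$$F^pH^q_P:=\ker\big(H^q(R)\to H^q(R/F^pR)\big).$$

The derivations of $k$ and the $\partial/\partial x_i$ act on $R$ through the second factor of $Y$. On $H^q_P$ they act by the product of the Gauss--Manin connection and the trivial connection. They send $F^pR$ to $F^{p-1}R$. Since they give all linear forms on $W$, condition (F2) holds.

\subsection{Proof that $h^q(X)$ is well-defined}

\begin{proposition}\label{hq}
The filtration above is an $A$-filtration, and $H^q(R/F^pR)=H^q_P/F^pH^q_P$. It is independent of the immersion and functorial in $X$.
\end{proposition}

\begin{proof}
Put $G=\bigoplus_aI^a/I^{a+1}$. By the Jacobian criterion, $J$ is locally generated by $I$ and functions $z_1,\dots,z_c$ such that $(x,z):Y\to\mathbb{A}^{e+c}_k$ is smooth. So locally $\gr_J\mathcal{O}_Y=G\otimes_A\mathcal{O}_X[z_1,\dots,z_c]$. Flat $A$-modules are free. Hence, for a fine enough cover, $\gr R$ is a complex of free, non-negatively graded $G$-modules, and $\gr R\otimes_Gk=\gr R_0$.

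Choose a homogeneous basis of $\gr R_0$ of the form $(\bar e_i,\bar b_l,d\bar b_l)$, where the $\bar e_i$ represent a basis of its cohomology. This cohomology is the Hodge cohomology of $X_0$. Lift $\bar e_i$ and $\bar b_l$ to elements $e_i,b_l\in R$ of the same filtration degrees. By the graded Nakayama lemma, the symbols of $(e_i,b_l,db_l)$ form a $G$-basis of $\gr R$. Thus $R/F^pR$ is the direct sum of the modules $(P/I^{p-\deg v})v$, where $v$ runs over these elements.

The $b_l$ and $db_l$ span an acyclic subcomplex of $R/F^pR$. Divide by it and pass to the limit over $p$. We obtain a complex $\bar R=\bigoplus Pe_i$ of finite free modules, filtered by $\bigoplus I^{p-p_i}e_i$, and a map $R\to\bar R$ which is a quasi-isomorphism modulo every $F^p$. It is then a quasi-isomorphism, since both filtrations are complete.

The Hodge spectral sequence of $X_0$ degenerates, so $\bar R^q$ has rank $\dim H^q$. This is also the rank of $H^q(\bar R)=H^q_P$. Since $P$ is a domain, the differential of $\bar R$ is zero. Hence $H^q_P=\bar R^q$ as filtered modules, and the formula for $H^q(R/F^pR)$ follows. Applying the same argument to the images of these elements in $R_0$ shows that the $e_i$ reduce to adapted bases of the $H^q$. This proves (F1).

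Given $f:X\to X'\subseteq Z'_A$, embed $X$ in $(Z\times Z')_A$. The two projections induce filtered maps of complexes. On cohomology these are the $P$-linear extensions of the identity and of $f_0^*$. By Lemma \ref{basis}, the first identifies the two filtrations on $H^q_P$. This proves the last assertion.
\end{proof}

\begin{definition}
We let $h^q(X)\in\M(A)$ be $h^q(X_0)$ with this $A$-filtration.
\end{definition}

\section{Comparison with $K$-theory and regulators}

\subsection{The infinitesimal part of Beilinson's conjecture}

\begin{theorem}\label{main}
Suppose that $A$ is a complete intersection and $X/A$ is smooth and projective. For every $n$ there is a spectral sequence
$$E_2^{p,q}=\Ext^p(\Q,h^q(X)(n))^\circ\Longrightarrow K_{2n-p-q}(X,X_0)^{(n)},$$
and it degenerates at $E_2$.
\end{theorem}

\begin{proof}
We use the notation of \S5, with $Z=\mathbb{P}^N$. Since $A$ is a complete intersection, both $X$ and $X_0$ are regularly immersed in $Y$. So Corollary \ref{kformula} applies.

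The decomposition $\Omega^1_Y=\Omega^1_{Y/\mathbb{A}^e_k}\oplus(\mathcal{O}_Y\otimes_kW)$ makes the \v{C}ech complex of $F^n_{J_0}\Omega_Y^\bullet/F^n_J\Omega_Y^\bullet$ a double complex. Its $j$-th column is
$$(F_{J_0}^{n-j}R/F^{n-j}R)\otimes_k\Lambda^jW,$$
where $F_{J_0}$ is the filtration of $R$ defined by $J_0$. Apply Proposition \ref{hq} to $X$ over $P/I$ and to $X_0$ over $P/\m$. In the second case the filtration on $H^q_P$ must be $F_\m$. By (\ref{C}), the $q$-th cohomology of the column is therefore $C^j(h^q(X)(n))$. The map induced between consecutive columns is the connection. We obtain a spectral sequence
$$H^jC(h^q(X)(n))\Longrightarrow K_{2n-j-q-1}(X,X_0)^{(n)}.$$
With $p=j+1$, Theorem \ref{ext} puts it in the required form.

For the degeneration we may assume that $X$ has pure relative dimension $d$. The \v{C}ech cocycle $\eta=(d\log(T_a/T_b))$ on $\mathbb{P}^N_\Q$ lies in $F^1$ and is closed for both differentials. Cup product with it maps the spectral sequence for $n$ to that for $n+1$, raising $q$ by two. By the hard Lefschetz theorem, $\eta^i:H^{d-i}\to H^{d+i}(i)$ is an isomorphism of filtered connections. It preserves the $A$-filtrations, so it identifies them by Lemma \ref{basis}. It is therefore an isomorphism on the $E_2$-terms. Deligne's Lefschetz argument \cite[\S1]{De}, applied to the sum of the spectral sequences over all $n$, shows that all further differentials vanish.
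\end{proof}

For example, let $X/k_m$ be a curve with geometrically connected closed fiber. Then $h^2(X)=\Q(-1)$ in the category built from Nori's, and the edge map is a surjection
$$K_3(X,X_0)^{(3)}\to\Ext^1(\Q,\Q(2))^\circ\simeq k^{\oplus(m-1)}.$$
The expected existence of this Leray map motivates the regulators of \cite{U3}. We do not compare it with the formulas given there.

\begin{corollary}
Let $k$ be a number field and $X/k_m$ smooth and projective. Then $K_{2n-i}(X,X_0)^{(n)}\simeq\Ext^1(\Q,h^{i-1}(X)(n))^\circ$, and this is a $k$-space of dimension
$$(m-1)\dim_k\big(H^{i-1}_{dR}(X_0/k)/F^n\big).$$
\end{corollary}

\begin{proof}
Here $W=k\,dt$, so $C(M(n))$ has two terms. Its differential is onto, because integration sends $F_\m^{n-1}$ to $F_\m^n$. Finally, for $j=0,1$, we have $\dim C^j(M(n))=(m-1)\sum_l\max(n-j-p_l,0)$.
\end{proof}

\subsection{Mixed Tate motives}

We first show that the hypothesis on $A$ is necessary. Geller and Weibel \cite{GW} found singular rings for which Beilinson--Soul\'e vanishing fails, and Vigu\'e-Poirrier \cite{VP} characterized graded complete intersections by vanishing conditions of this kind.

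\begin{proposition}\label{ci}
The ring $A$ is a complete intersection if and only if $K_{2n}(A,\m A)^{(n)}=0$ for all $n\ge1$.
\end{proposition}

\begin{proof}
For a complete intersection the vanishing follows from Corollary \ref{kformula}. Conversely, assume the vanishing. In this proof we write $B=k[x_1,\dots,x_e]$ and regard $I$ as an ideal of $B$. Let $Q=B[y_\beta]\to A$ be a free dg resolution, with the $y_\beta$ in negative degrees. By Theorem \ref{goodwillie}, $H^{-1}(\Omega_Q^{<n})=0$ for all $n$.

Adjoin to the de Rham algebra $\Omega_Q$ variables $\ell_\alpha$ of degree $0$, with $d\ell_\alpha=w_\alpha$. Filter $\Omega_Q[\ell_\alpha]$ by the sum of the form degree and the degree in the $\ell_\alpha$. The map $\Omega_Q[\ell_\alpha]\to\Omega_{Q/B}$ which kills $W$ and the $\ell_\alpha$ is a filtered quasi-isomorphism. Indeed, the $p$-th graded piece of the source is $\bigoplus_{a+b+j=p}\Omega^a_{Q/B}\otimes S^b\otimes\Lambda^jW$, and we filter by $a$ as in Lemma \ref{poincare}. On the other hand, the degree in the $\ell_\alpha$ gives a finite filtration of $\Omega_Q[\ell_\alpha]/F^n$ whose graded pieces are sums of copies of the complexes $\Omega_Q^{<n-b}$. Hence
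$$H^{-1}(\Omega^{<n}_{Q/B})=0\quad\text{for all }n.$$

Let $y_1,\dots,y_s$ be the variables of degree $-1$, with boundaries $f_1,\dots,f_s$ generating $I$. The complex $\Omega_{Q/B}^{<n}$ lies in degrees $\le0$. Its term of degree $0$ is $B[dy_1,\dots,dy_s]/(dy)^n$. The boundaries are generated by the $f_i+dy_i$ and by the $\sum a_i\,dy_i$ with $\sum a_if_i=0$. So its $H^0$ is $B/I^n$. In the same way, the $H^0$ of the part of form degree exactly $n$ is $\Sym^n_A(I/I^2)$. The long exact sequence for $\Omega_{Q/B}^{<n+1}\to\Omega_{Q/B}^{<n}$ now gives
$$\Sym^n_A(I/I^2)\simeq I^n/I^{n+1}.$$
If $c=\dim_kI/\m I$, the left side has length at least $\binom{n+c-1}{n}$. The right side has length $O(n^{e-1})$ by Hilbert--Samuel theory. So $c\le e$, and $A$ is a complete intersection.
\end{proof}

Recall that a \emph{mixed Tate category} is a Tannakian category whose simple objects are the pairwise non-isomorphic powers $\Q(n)$ of an invertible object, and in which $\Ext^1(\Q,\Q(n))=0$ for $n\le0$. \emph{From now on $k$ is a number field.} We take $\M(k)=\MT(k)$ and write $\MT(A)$ for $\M(A)$.

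\begin{theorem}\label{tate}
The category $\MT(A)$ is a mixed Tate category. If $A$ is a complete intersection, then
$$\Ext^i_{\MT(A)}(\Q,\Q(n))\simeq K_{2n-i}(A)^{(n)}\qquad\text{for all }i,n\ge0.$$
If $A$ is not a complete intersection, no mixed Tate category has these extension groups.
\end{theorem}

\begin{proof}
Let $M\ne0$, and choose $\Q(n)\subseteq M_0$ of lowest weight. Then $F^{-n}H_P=H_P$, so the inclusion is a morphism in $\MT(A)$. Hence the $\Q(n)$ are the only simple objects. For $n\le0$ we have $C(\Q(n))=0$, so the first assertion follows from Theorem \ref{ext}.

In general $C^j(\Q(n))=(\m^{n-j}/I^{n-j})\otimes\Lambda^jW$. For a complete intersection, this is the complex in Corollary \ref{kformula} for $Y=\mathbb{A}^e_k$. So $\Ext^i(\Q,\Q(n))^\circ\simeq K_{2n-i}(A,\m A)^{(n)}$. The complementary summands $\Ext^i_{\MT(k)}(\Q,\Q(n))$ and $K_{2n-i}(k)^{(n)}$ agree by \cite{Le}, \cite[\S1]{DG}.

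In any mixed Tate category, $\Hom(\Q,\Q(n))=0$ for $n\ge1$. The last assertion therefore follows from Proposition \ref{ci}.
\end{proof}

Let $\g_A$ be the negatively graded pro-nilpotent Lie algebra whose graded representations form $\MT(A)$. Goncharov's freeness conjecture (see \cite{Gon}) predicts that the part of degree $\le-2$ is free, and also predicts its generators. The first prediction holds here.

\begin{corollary}
The ideal $\mathfrak{n}\subseteq\g_A$ of elements of degree $\le-2$ is free.
\end{corollary}

\begin{proof}
Choose the presentation with $I\subseteq\m^2$. The classes of the $K_\alpha$ in $\Ext^1(\Q(-1),\Q)=k^\times_\Q\oplus\m/I$ are then linearly independent. Complete them to a basis, and form $\Lg'$ from the additional extensions as we formed $\Lg$. Then $\Lg'\otimes\Lg$ is the ring of functions on $\g_A/\mathfrak{n}$. By Shapiro's lemma, $H^2(\mathfrak{n},\Q)=\bigoplus_n\Ext^2(\Q,\Lg'\otimes\Lg(n))$. This vanishes by Lemma \ref{poincare}, Theorem \ref{ext} and the vanishing of $\Ext^2$ in $\MT(k)$.
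\end{proof}

\subsection{Regulators on $k_m$}

Let $P=k[[t]]$ and $I=(t^m)$, with $m\ge2$. A prime denotes $d/dt$. For a power series $f$, let $t_r(f)$ be the coefficient of $t^r$, and let $f_{\ge a}$ be the sum of the terms of degree at least $a$.

The realization $H$ of an object of $\MT(k)$ is the tensor product of $k$ with the underlying graded $\Q$-space of the corresponding representation of $\g_k$. This grading splits the Hodge filtration \cite[\S2]{DG}.

\begin{proposition}\label{normal}
The category $\MT(k_m)$ is equivalent to the category of objects of $\MT(k)$ endowed with arbitrary $k$-linear endomorphisms $a_{n,r}$ of $H$ of degree $-n$, for $n\ge1$ and $(n-1)m<r<nm$. On tensor products the $a_{n,r}$ act by the Leibniz rule.
\end{proposition}

\begin{proof}
Consider the automorphisms $g$ of $H_P$ with $g(0)=1$ which carry the constant $k_m$-filtration to a given one. By Lemma \ref{basis} they exist. They are unique up to right multiplication by the $h$ with $h(0)=1$ whose component of degree $-n$ is divisible by $t^{nm}$ for all $n\ge1$. By (\ref{matrix}), condition (F2) says that the component of degree $-n$ of $\omega=g^{-1}g'$ is divisible by $t^{(n-1)m}$ for all $n\ge1$.

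Let $c\in\End(H)$ have degree $-n$, with $n\in\mathbb{Z}$, and let $r\ge1$. Call the term $ct^{r-1}$ \emph{removable} if $r\ge nm$. In that case, replacing $g$ by $g(1-ct^r/r)$ changes $\omega$ by $-ct^{r-1}$ modulo $t^r$. By induction on $r$, there is a $g$ for which $\omega$ has no removable terms, that is,
$$g^{-1}g'=\sum_{n\ge1}\ \sum_{(n-1)m<r<nm}a_{n,r}t^{r-1}.$$
This $g$ is unique, because the lowest non-constant term of any $h\ne1$ would produce a removable term. Conversely, any $a_{n,r}$ determine $g$, and hence a $k_m$-filtration.

Uniqueness gives the compatibility with direct sums and tensor products. Applied to the automorphism $1+f$ of $M\oplus M'$, it shows that every morphism $f:M\to M'$ commutes with $g$, and hence with the $a_{n,r}$. Conversely, a map which commutes with the $a_{n,r}$ commutes with $g$.
\end{proof}

Thus $\g_{k_m}$ is the free product of $\g_k$ with the free Lie algebra on the elements $\tau(a_{n,r})$, where $\tau$ runs over a basis of $\Hom_\Q(k,\Q)$. Let $L_n(k_m)$ be the continuous dual of its part of degree $-n$. This is the weight $n$ part of the motivic Lie coalgebra. The forms which vanish on commutators make up $\Ext^1(\Q,\Q(n))=K_{2n-1}(k_m)^{(n)}$.

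\begin{definition}
For $(n-1)m<r<nm$, the \emph{regulator} $\operatorname{reg}_{n,r}:L_n(k_m)\to k$ is evaluation on $a_{n,r}$.
\end{definition}

The group $H^0C(\Q(n))$ has the $k$-basis $t^r$, for $(n-1)m<r<nm$. On the extension attached to $v$ in the proof of Theorem \ref{ext}, $\operatorname{reg}_{n,r}$ takes the value $-r\,t_r(v)$. So these $m-1$ regulators give an isomorphism
\begin{equation}\label{complete}
K_{2n-1}(k_m,(t))^{(n)}\xrightarrow{\ \sim\ }k^{\oplus(m-1)}.
\end{equation}

We finally compute them on polylogarithms. For $s\in k\setminus\{0,1\}$, the polylogarithm motive at $s$ \cite{BD}, \cite{DG} has a basis $e_0,\dots,e_n$, with $e_j$ of degree $-j$. The Lie algebra $\g_k$ acts through the span of operators $N,E_1,\dots,E_n$. Here $Ne_0=0$ and $Ne_j=e_{j+1}$ for $j\ge1$, with $e_{n+1}=0$. The operator $E_j$ sends $e_0$ to $e_j$ and kills the other basis vectors.

For $x\in P$ with $x(0)=s$, the equation
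$$g^{-1}g'=(\log x)'N-(\log(1-x))'E_1,\qquad g(0)=1,$$
defines an object of $\MT(k_m)$. It is the pullback of the object for $s+t$ along $t\mapsto x-s$. By Lemma \ref{taylor}, it depends only on the image of $x$ in $k_m$. Let $\{x\}_n\in L_n(k_m)$ be its matrix coefficient from $e_0$ to $e_n$.

\begin{proposition}\label{polylog}
Write $x=se^u$ with $u=u_1t+\dots+u_{m-1}t^{m-1}$, and put
$$f_1=-\log\frac{1-se^u}{1-s},\qquad f_{j+1}=-\int_0^tu'\cdot(f_j)_{\ge jm}\,dt.$$
Then $\operatorname{reg}_{n,r}\{x\}_n=r\,t_r(f_n)$. In particular, $\operatorname{reg}_{2,r}\{x\}_2=\ell i_{m,r}(x)$.
\end{proposition}

\begin{proof}
We start from $\omega=u'N+f_1'E_1$, where $u'N$ has no removable terms. Replacing $g$ by $g(1-cE_j)$ adds $-c'E_j-u'cE_{j+1}$ to $\omega$. Doing this with $c=(f_j)_{\ge jm}$ for $j=1,\dots,n$ in turn removes all removable terms. This gives the formula. For $n=2$ it reads
$$\sum_{1\le i\le r-m}i\,u_i\,t_{r-i}\Big(\log\frac{1-se^u}{1-s}\Big),$$
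which is the definition of $\ell i_{m,r}$ in \cite[\S2]{U3}.
\end{proof}

\begin{corollary}
Every element of $K_{2n-1}(k_m,(t))^{(n)}\subseteq L_n(k_m)$ is a $\Q$-linear combination of the classical polylogarithms $\{\frac12e^{\lambda t}\}_n$, with $\lambda\in k$.
\end{corollary}

\begin{proof}
Fix $\lambda$, and consider $\{\frac12e^{\mu\lambda t}\}_n$ as a function of $\mu\in\Q$. In the corresponding representation, $\tau(a_{j,r})$ acts as $\mu^r$ times a fixed operator. This operator is a multiple of $E_j$, plus a multiple of $N$ if $j=r=1$. So the function is a polynomial in $\mu$, and by interpolation its coefficients are linear combinations of its values.

The $E_j$ commute with each other, and $[N,E_j]=E_{j+1}$. Hence a non-zero contribution to a commutator of degree $-n$ involves one $E_j$ with $j<n$, and $n-j$ copies of $N$. Its degree in $\mu$ is at most $jm-1+n-j\le(n-1)m$. So for $(n-1)m<r<nm$, the coefficient $\xi_r(\lambda)$ of $\mu^r$ vanishes on commutators. It also vanishes on $\g_k$, and therefore lies in $K_{2n-1}(k_m,(t))^{(n)}$.

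For $u=\lambda t$, the truncations in Proposition \ref{polylog} do not affect $t_r(f_n)$, because $r-(n-j)\ge jm$ for $j<n$. We find
$$\operatorname{reg}_{n,r}\xi_r(\lambda)=\frac{(-1)^{n-1}\lambda^r}{(r-1)!}\sum_{\nu\ge1}\frac{\nu^{r-n}}{2^\nu}.$$
The sum is a positive rational number, and the other regulators vanish on $\xi_r(\lambda)$. Since the $r$-th powers span $k$ over $\Q$, the result follows from (\ref{complete}).
\end{proof}

\end{document}
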